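\documentclass[12pt,a4paper,reqno]{article}

\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{d}

\begin{document}

\title{Velocity, fluctuations and sharp deviation bounds for an infection on the zero range process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
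We consider an infection carried by the particles of a stationary one-dimensional zero range process, started from the particles on the negative half-line. Baldasso and Teixeira showed that its front stays between two lines of positive slope, and asked whether it has an asymptotic velocity. We prove that it does, at every density, and that its fluctuations converge to a non-degenerate Brownian motion. We also find the order of the deviation probabilities. The front gets a distance $L$ ahead of any faster line with probability $e^{-\Theta(L)}$, and it falls a distance $L$ behind any slower line of positive slope with probability $e^{-\Theta(\sqrt L)}$. The proofs use no renewal structure. Their starting point is a decoupling of past and future along lines of arbitrarily small positive speed.
\end{abstract}

\noindent Mathematics Subject Classification: 60K35, 60K37, 60F17, 60F10.

\section{Introduction}

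An infection in a moving population advances in two ways: it is carried by the individuals who have it, and it is passed on when individuals meet. Most rigorous results on this mechanism concern independent random walks, as in the frog model~\cite{cqr,br10} and in the model of Kesten and Sidoravicius~\cite{ks05,ks08}. This paper deals with the one-dimensional model of Baldasso and Teixeira~\cite{bt}, in which the individuals interact through zero range dynamics.

In the zero range process $(\eta_t)$ on $\ZZ$, a site holding $k$ particles sends one of them, at rate $g(k)$, to a uniformly chosen neighbor. As in~\cite{bt}, we suppose that $g(0)=0$ and that, for constants $0<\Gamma_-\le1\le\Gamma_+$,
\begin{equation}\label{eq:g}
\Gamma_-\le g(k)-g(k-1)\le\Gamma_+\qquad\text{for all }k\ge1.
\end{equation}
For each density $\rho>0$ there is an invariant product measure $\mu_\rho$, and $\PP_\rho$ denotes the law of the corresponding stationary process.

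At time zero, the particles in $(-\infty,0]$ are infected and the others are healthy. Infection is permanent, and it passes at once to every particle on the site of an infected one. The \emph{front} $r_t$ is the position of the rightmost infected particle at time $t$.

Theorems 1.1 and 1.2 of~\cite{bt} state that, for every $\rho>0$, there are $0<\alpha<\beta<\infty$ and $c,C>0$ such that, for all $L\ge1$,
\begin{equation}\label{eq:bt}
\PP_\rho\big[r_t\le\alpha t-L\text{ or }r_t\ge\beta t+L,\text{ for some }t\ge0\big]\le Ce^{-c\log^{5/4}L}.
\end{equation}
Closing the gap between the two slopes, so as to obtain a law of large numbers, is posed there as an open problem. Our first theorem solves it.

\begin{teo}\label{t:lln}
For every $\rho>0$ there exists $v=v(\rho)\in(0,\infty)$ such that $r_t/t\to v$, $\PP_\rho$-almost surely. Moreover, for every $p\ge1$,
\begin{equation}\label{eq:moments}
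\|r_t-vt\|_p\le C(p,\rho)\sqrt{1+t}\qquad\text{for all }t\ge0.
\end{equation}
The function $\rho\mapsto v(\rho)$ is continuous and non-decreasing.
\end{teo}

The second theorem is the sharp form of~\eqref{eq:bt}, both in the slopes and in the order of the tails.

\begin{teo}\label{t:tails}
Let $\rho>0$ and $0<v_-<v(\rho)<v_+$. There exist $c,C>0$ such that, for all $L\ge1$,
\begin{align}
e^{-CL}&\le\PP_\rho\big[r_t\ge v_+t+L,\text{ for some }t\ge0\big]\le Ce^{-cL},\label{eq:fast}\\
e^{-C\sqrt L}&\le\PP_\rho\big[r_t\le v_-t-L,\text{ for some }t\ge0\big]\le Ce^{-c\sqrt L}.\label{eq:slow}
\end{align}
\end{teo}

The proof also shows that $\PP_\rho[r_t\ge v_+t]=e^{-\Theta(t)}$ and $\PP_\rho[r_t\le v_-t]=e^{-\Theta(\sqrt t)}$ as $t\to\infty$. Our third theorem describes the typical fluctuations.

\begin{teo}\label{t:clt}
For every $\rho>0$ there exists $\sigma=\sigma(\rho)\in(0,\infty)$ such that, under $\PP_\rho$ and as $T\to\infty$,
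\[
\Big(\frac{r_{Tu}-vTu}{\sigma\sqrt T}\Big)_{u\ge0}
\]
converges in law, in the Skorokhod topology, to a standard Brownian motion.
\end{teo}

Apart from classical facts, the proofs use two published results: the bound~\eqref{eq:bt}, and the logarithmic Sobolev inequality of Dai Pra and Posta~\cite{dp}, stated in~\eqref{eq:lsi}.

\paragraph{Proof overview.}
A particle added to the system moves as a slowed-down simple random walk, whereas the front is ballistic by~\eqref{eq:bt}. The front therefore outruns the influence of the particles behind it. By reversibility, the particles ahead of it have had just as little influence on its past. This allows us to write $r_{s+t}$ as the sum of $r_s$, an independent copy of $r_t$ and a small error, which leads to Theorems~\ref{t:lln} and~\ref{t:clt}. The error is bounded by a small power of the standard deviations of $r_s$ and $r_t$. It follows that the variance either stays bounded or grows linearly. The first option is impossible because fronts started from nearby points can merge.

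These errors are too large to give Theorem~\ref{t:tails}, and each tail needs its own argument. For~\eqref{eq:fast} we prove a recursive inequality for the Laplace transforms of passage times, in which all errors are multiplicative. For~\eqref{eq:slow} we show that a slow front forces the environment to contain, for a positive fraction of the time, an atypical region somewhere. A multiscale use of the logarithmic Sobolev inequality shows that this costs at least $e^{-c\sqrt t}$, wherever the region is and however it moves.

\paragraph{Decoupling.}
A function of the trajectory is \emph{supported} in $W\subset\ZZ\times\RR$ if it depends only on $(\eta_t(x))_{(x,t)\in W}$. The independence that we need is the following.

\begin{teo}\label{t:dec}
For every $a>0$ there exist $c,C>0$, depending only on $a$ and $\Gamma_+$, with the following property. If $\ell\ge0$ and $f_1,f_2$ take values in $[0,1]$ and are supported in the wedges
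\[
W_1=\{(x,t):t\le0,\ x\le at\},\qquad W_2=\{(x,t):t\ge0,\ x\ge\ell+at\},
\]
respectively, then
\[
\big|\EE_\rho[f_1f_2]-\EE_\rho[f_1]\EE_\rho[f_2]\big|\le C\rho\,e^{-c\ell}.
\]
\end{teo}

It is important that $a$ may be arbitrarily small and that the wedges are unbounded. The horizontal decoupling of~\cite{bt} requires a spatial separation that is a large multiple of the time separation. Baldasso, Hil\'ario and Ornelas~\cite{bho} recently removed this restriction for boxes, by giving priorities to the particles. Our proof uses the same idea, together with time reversal.

\paragraph{Related works.}
For independent walks, that is, for $g(k)=k$, Kesten and Sidoravicius proved linear growth~\cite{ks05} and then a shape theorem~\cite{ks08}. B\'erard and Ram\'irez~\cite{br16} obtained the central limit theorem in dimension one. Their renewal structure depends on the independence of the walks, but the idea of separating past and future by a sloped line and reversing time comes from that work. To our knowledge, Theorem~\ref{t:tails} is new even for $g(k)=k$.

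When healthy particles do not move, the central limit theorem is due to Comets, Quastel and Ram\'irez~\cite{cqr}. For that model, B\'erard and Ram\'irez~\cite{br10} found that speed-ups are exponentially unlikely while slowdowns are not. Jara, Moreno and Ram\'irez~\cite{jmr} treated a front in an exclusion process.

On the zero range process, extinction and survival of an infection with recovery are studied in~\cite{bho}. Arcanjo, Baldasso, Hil\'ario and dos Santos~\cite{abhs}, building on Hil\'ario, Kious and Teixeira~\cite{hkt}, proved a law of large numbers for random walks in this environment that have bounded rates and are fast enough. The front has unbounded rates and may be slow, so it is not covered by their theorem.

Several of our tools are classical. Deducing a central limit theorem from approximate additivity is familiar from the study of the range of a random walk~\cite{legall}. The lower bound in~\eqref{eq:slow} is the usual trapping estimate~\cite{bl}. Bounding time averages through the Dirichlet form is standard in hydrodynamics~\cite{kl}. For large deviations of occupation times see~\cite{landim}, and for additive functionals of zero range processes see~\cite{st}.

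\begin{remark}
We do not identify the constants in the exponents of Theorem~\ref{t:tails}, and we do not treat higher dimensions.
\end{remark}

\paragraph{Structure of the paper.}
Section~\ref{s:zrp} recalls the zero range process and a coupling for it, and Section~\ref{s:dec} proves Theorem~\ref{t:dec}. Section~\ref{s:inf} establishes the approximate additivity of the front. Theorems~\ref{t:lln} and~\ref{t:clt} are proved in Section~\ref{s:lln}. The two halves of Theorem~\ref{t:tails} occupy Sections~\ref{s:fast} and~\ref{s:slow}, with two technical lemmas left to the appendices.

Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on $g$, on $\rho$ and on parameters that have been fixed. We write $O(\ell^{-\infty})$ for a quantity bounded in absolute value by $C_q\ell^{-q}$ for every $q$, and we usually omit $\rho$ from $\PP_\rho$.

\section{The zero range process}\label{s:zrp}

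This section collects what is needed about the environment; see~\cite{andjel,kl} for background. The generator is
\[
\mathcal Lf(\eta)=\frac12\sum_{|x-y|=1}g(\eta(x))\big[f(\eta^{x,y})-f(\eta)\big],
\]
where $\eta^{x,y}$ results from moving one particle from $x$ to $y$. We only use initial configurations of at most polynomial growth. The process started from such an $\eta$ is the limit of the processes started from larger and larger finite parts of $\eta$, and its law is denoted by $\PP^\eta$. Almost surely, there are finitely many jumps in each bounded space-time region, and no two jumps are simultaneous.

The marginals of $\mu_\rho$ give to $k$ a weight proportional to $\phi^k/(g(1)\cdots g(k))$, with $\phi$ chosen so that the mean is $\rho$. They increase stochastically with $\rho$ and have all exponential moments. Writing $\eta(I)=\sum_{x\in I}\eta(x)$, Bernstein's inequality gives
\begin{equation}\label{eq:conc}
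\mu_\rho\big[\,|\eta(I)-\rho|I||\ge\delta|I|\,\big]\le2e^{-c\delta^2|I|},\qquad\delta\in(0,1],
\end{equation}
with $c$ uniform for $\rho$ in compact subsets of $(0,\infty)$. The measure $\mu_\rho$ is reversible. We define the stationary process for all $t\in\RR$; its law is invariant under translations, time reversal and reflection of space.

\subsection{Adding particles}

Let $S$ be a simple random walk started at $0$, with jump rate $\Gamma_+$. For $b\in(0,1]$ the process $\exp(bS_u-\Gamma_+b^2u)$ is a supermartingale, and so
\begin{equation}\label{eq:walk}
\PP\big[S_u\ge z+\Gamma_+bu,\text{ for some }u\ge0\big]\le e^{-bz}.
\end{equation}
The next lemma is a version of the standard coupling with second class particles.

\begin{lemma}\label{l:add}
Let $\xi_0\le\eta_0$, and let $y_1,y_2,\dots$ list the positions of the particles of $\eta_0-\xi_0$. One can construct zero range processes $\xi$ and $\eta$ with these initial states, and independent copies $S^1,S^2,\dots$ of $S$ that are independent of $\xi$, so that
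\[
\eta_t=\xi_t+\sum_i\delta_{Y^i_t},\qquad Y^i_t=y_i+S^i_{a_i(t)},
\]
where each $a_i$ is continuous and increasing, with $0\le a_i(t)\le t$. If $\xi_0=0$, then $Y^1$ is a simple random walk of rate $g(1)$ that depends only on $S^1$.
\end{lemma}

\begin{proof}
Put $\xi^0=\xi$. Given $\xi^{i-1}$, define $Y^i_t=y_i+S^i_{a_i(t)}$ through the time change
\[
a_i(t)=\frac1{\Gamma_+}\int_0^t\Big[g\big(\xi^{i-1}_s(Y^i_s)+1\big)-g\big(\xi^{i-1}_s(Y^i_s)\big)\Big]ds.
\]
By~\eqref{eq:g}, the integrand lies in $(0,\Gamma_+]$. When $Y^i$ shares its site with $k$ particles of $\xi^{i-1}$, it jumps at rate $g(k+1)-g(k)$. Hence $\xi^i=\xi^{i-1}+\delta_{Y^i}$ is again a zero range process. Now let $i\to\infty$. By~\eqref{eq:walk} and the Borel--Cantelli lemma, only finitely many $Y^i$ visit any bounded space-time region.
\end{proof}

We call the $Y^i$ \emph{second class particles}. The construction works equally well on a finite interval or a discrete torus. For $W\subset\ZZ\times[0,\infty)$, let
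\[
q_W(y)=\PP\big[y+S_u=z\text{ for some }(z,t)\in W\text{ and }u\le t\big].
\]
If $f$ takes values in $[0,1]$ and is supported in $W$, a union bound gives
\begin{equation}\label{eq:influence}
\big|\EE^{\eta_0}[f]-\EE^{\xi_0}[f]\big|\le\sum_y\big(\eta_0(y)-\xi_0(y)\big)\,q_W(y).
\end{equation}

\section{Lateral decoupling}\label{s:dec}

The decoupling follows by applying~\eqref{eq:influence} in both directions of time.

\begin{proof}[Proof of Theorem~\ref{t:dec}]
Let $F_i(\eta_0)=\EE[f_i\mid\eta_0]$. The Markov property gives $\EE[f_1f_2]=\EE[F_1F_2]$. Let $\eta^-$ and $\eta^+$ be the parts of $\eta_0$ in $(-\infty,\ell/2]$ and in $(\ell/2,\infty)$, and put $b=\min\{1,a/\Gamma_+\}$. By~\eqref{eq:walk}, $q_{W_2}(y)\le e^{-b(\ell-y)}$. Therefore
\[
\EE\big|F_2(\eta_0)-F_2(\eta^+)\big|\le\rho\sum_{y\le\ell/2}e^{-b(\ell-y)}\le C\rho\,e^{-b\ell/2}.
\]
Given $\eta_0$, the time-reversed process has law $\PP^{\eta_0}$. So the same bound holds for $\EE|F_1(\eta_0)-F_1(\eta^-)|$. Since $\eta^-$ and $\eta^+$ are independent, the theorem follows.
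\end{proof}

\section{The infection process}\label{s:inf}

We now turn to the front. After listing its basic properties, we show that it can be restarted at any time at a small cost.

\subsection{Open paths}

A c\`adl\`ag nearest-neighbor path $\gamma$ is \emph{open} if $\eta_t(\gamma_t)\ge1$ at all times and $\gamma$ steps from $x$ to $y$ only when a particle does. For $(x,s)\in\ZZ\times\RR$, let $(r^{x,s}_t)_{t\ge s}$ be the following open path. It starts at the rightmost site of $(-\infty,x]$ that is occupied at time $s$. It steps right whenever a particle jumps to the right from its site. It steps left only when the last particle on its site jumps to the left.

This is the front of the infection started at time $s$ from the particles in $(-\infty,x]$. In particular $r=r^{0,0}$, and $(r^{x,s}_{s+t}-x)_{t\ge0}$ has the law of $r$. The rules above show that
\begin{equation}\label{eq:nocross}
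\text{an open path that is weakly to the left of a front stays so forever.}
\end{equation}
Hence, for $t\ge s$, we have $r_t\le r^{x,s}_t$ if $r_s\le x$, and $r_t\ge r^{x,s}_t$ if $r_s\ge x$.

In the coupling of Lemma~\ref{l:add}, every open path of $\xi$ is open for $\eta$. So fronts are monotone in the initial configuration. Applying the lemma at time $s$, with $\xi=0$ and $y_1=r_s$, we also see that
\begin{equation}\label{eq:srw}
\begin{gathered}
\text{given the past up to time $s$, the process $(r_{s+t}-r_s)_{t\ge0}$}\\
\text{dominates a simple random walk of rate $g(1)$.}
\end{gathered}
\end{equation}

For the rest of this section, fix a compact set of densities in $(0,\infty)$. By monotonicity,~\eqref{eq:bt} holds with the same $\alpha,\beta,c,C$ on this set. Thus the events
\begin{equation}\label{eq:G}
G(x,s,\ell)=\big\{\alpha u-\ell\le r^{x,s}_{s+u}-x\le\beta u+\ell,\text{ for all }u\ge0\big\}
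\end{equation}
have probability $1-O(\ell^{-\infty})$. In particular, $\|r_t\|_p\le C_p(1+t)$ for every $p\ge1$.

\subsection{Restarting the front}

Let $\cH_s$ be the $\sigma$-field generated by $(r_u)_{0\le u\le s}$.

\begin{prop}\label{p:restart}
There exists $C_0$ with the following property. Let $s,t\ge0$, $x,y\in\ZZ$, and let $\ell\ge3$ be an integer. If $A\in\cH_s$ and $A\subset\{r_s=x\}$, then
\begin{align}
\PP[A,\ r_{s+t}-r_s\ge y+C_0\ell]&\le\PP[A]\,\PP[r_t\ge y]+O(\ell^{-\infty}),\label{eq:U}\\
\PP[A,\ r_{s+t}-r_s\le y-C_0\ell]&\le\PP[A]\,\PP[r_t\le y]+O(\ell^{-\infty}).\label{eq:L}
\end{align}
The error terms are uniform in $s,t,x,y,A$ and in the density.
\end{prop}

\begin{proof}
We first confine the past. Reversing time and reflecting space, we obtain a backward front $(l_u)_{u\le s}$, started from $[x+1,\infty)$ at time $s$. The process $(x+1-l_{s-u})_{u\ge0}$ has the law of $r$. Read forwards, $l$ is an open path that ends in $[x+1,\infty)$. So on $\{r_s=x\}$, property~\eqref{eq:nocross} forces $l_0>0$ and $r_u<l_u$ for all $u\in[0,s]$.

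Apply~\eqref{eq:G} to $l$. We find that $A$ differs, by a set of probability $O(\ell^{-\infty})$, from
\[
A'=A\cap\big\{0\le x+1+\ell-\alpha s\big\}\cap\big\{r_u\le x+1+\ell-\alpha(s-u),\text{ for all }u\in[0,s]\big\}.
\]
The steps of a front are determined by its own site and the two neighboring sites. Hence $A'$ is supported in the wedge $\{(z,u):u\le s,\ z\le x+2\ell-\frac\alpha2(s-u)\}$.

Next we confine the future. Let $w\ge0$ and $x'\ge x+5\ell+\alpha w/2$, and let $B$ be an event determined by $r^{x',s+w}$. Then $B\cap G(x',s+w,\ell)$ is supported in $\{(z,u):u\ge s,\ z\ge x+3\ell+\frac\alpha2(u-s)\}$. Theorem~\ref{t:dec} with $a=\alpha/2$ now gives
\begin{equation}\label{eq:factor}
\PP[A\cap B]=\PP[A]\,\PP[B]+O(\ell^{-\infty}).
\end{equation}

To prove~\eqref{eq:U}, take $w=0$ and $x'=x+5\ell$. On $A$ we have $r_{s+t}\le r^{x',s}_{s+t}$, so it suffices to use~\eqref{eq:factor} with $B=\{r^{x',s}_{s+t}-x'\ge y\}$.

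To prove~\eqref{eq:L}, take $w=12\ell/\alpha$ and $x'=x+11\ell$, and put $K=\lceil\beta w+\ell\rceil$. Suppose first that $t\ge w$. On $A\cap G(x,s,\ell)$ we have $r_{s+w}\ge x'$, and hence $r_{s+t}\ge r^{x',s+w}_{s+t}$. By~\eqref{eq:factor},
\[
\PP[A,\ r_{s+t}-r_s\le y-K]\le\PP[A]\,\PP[r_{t-w}\le y-K]+O(\ell^{-\infty}).
\]
On $G(0,0,\ell)$ we have $r_w\le K$, and so $r_t\le r^{K,w}_t$. The latter variable has the law of $K+r_{t-w}$. Therefore $\PP[r_{t-w}\le y-K]\le\PP[r_t\le y]+O(\ell^{-\infty})$, and~\eqref{eq:L} follows once $C_0\ell\ge K$.

Now suppose that $t<w$. If $y\ge K$, then $\PP[r_t\le y]=1-O(\ell^{-\infty})$. If $y<K$ and $C_0\ell\ge K+\ell$, then the event on the left of~\eqref{eq:L} is disjoint from $G(x,s,\ell)$. In both cases~\eqref{eq:L} holds.
\end{proof}

We turn these inequalities into a coupling. Write $\sigma_t$ for the standard deviation of $r_t$.

\begin{prop}\label{p:add}
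For $s,t\ge0$, one can write
\[
r_{s+t}=r_s+Z+\Delta,
\]
where $Z$ has the law of $r_t$, is independent of $\cH_s$, and is a function of $(r_u)_{u\le s+t}$ and of an independent uniform variable. For all $p\ge1$ and $\kappa>0$, uniformly in $s$, $t$ and the density,
\begin{equation}\label{eq:Delta}
\|\Delta\|_p\le C_{p,\kappa}(1+\sigma_s+\sigma_t)^\kappa.
\end{equation}
\end{prop}

\begin{proof}
Let $Y=r_{s+t}-r_s$ and $F(y)=\PP[Y\le y\mid\cH_s]$. Let $U'$ be an independent uniform variable on $[0,1]$. Then
\[
U=F(Y-1)+U'\big(F(Y)-F(Y-1)\big)
\]
is uniform and independent of $\cH_s$, and $Y$ is the $U$-quantile of $F$. Define $Z$ as the $U$-quantile of the law of $r_t$, and set $\Delta=Y-Z$. For this coupling,
\[
\PP[Z<y,\ Y\ge y+C_0\ell\mid\cH_s]=\big(\PP[Y\ge y+C_0\ell\mid\cH_s]-\PP[r_t\ge y]\big)^+.
\]
Apply~\eqref{eq:U} to the event that $r_s=x$ and the right side is positive. This gives $\PP[r_s=x,\ Z<y,\ Y\ge y+C_0\ell]=O(\ell^{-\infty})$. Arguing in the same way with~\eqref{eq:L}, we conclude that, uniformly in $x$ and $z$,
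\[
\PP[r_s=x,\ Z=z,\ |\Delta|>\ell]=O(\ell^{-\infty}).
\]

Let $b=\max\{p,1/\kappa\}$. Sum the last bound over $|x-\EE r_s|\le\ell^b$ and $|z-\EE r_t|\le\ell^b$, and use Chebyshev's inequality for the other values. We obtain
\[
\PP[|\Delta|>\ell]\le(\sigma_s^2+\sigma_t^2)\,\ell^{-2b}+O(\ell^{-\infty})\le C(1+\sigma_s+\sigma_t)^2\,\ell^{-2b}.
\]
As $2b>p$, this implies $\|\Delta\|_p\le C(1+\sigma_s+\sigma_t)^{1/b}$.
\end{proof}

Since $\sigma_t\le C(1+t)$, we have in particular
\begin{equation}\label{eq:Delta2}
\|\Delta\|_p\le C_p(1+s+t)^{1/10}.
\end{equation}
Given $m\ge1$, apply the proposition with $s=jm$ and $t=m$, for $j=0,1,\dots$, using independent auxiliary variables. Each new $Z$ is independent of the earlier ones. Therefore
\begin{equation}\label{eq:blocks}
r_{nm}=r_0+\sum_{j=0}^{n-1}(Z_j+\Delta_j),\qquad\|\Delta_j\|_p\le C_p\big((j+1)m\big)^{1/10},
\end{equation}
where the $Z_j$ are independent copies of $r_m$.

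\section{Velocity and fluctuations}\label{s:lln}

This section derives Theorems~\ref{t:lln} and~\ref{t:clt} from Proposition~\ref{p:add}.

\subsection{Proof of Theorem~\ref{t:lln}}

Take $s=t\ge1$ in Proposition~\ref{p:add}. By~\eqref{eq:Delta2},
\[
|\EE r_{2t}-2\EE r_t|\le Ct^{1/10},\qquad|\sigma_{2t}-\sqrt2\,\sigma_t|\le Ct^{1/10}.
\]
Summing along powers of two, we find finite numbers $v$ and $\sigma\ge0$ with
\begin{equation}\label{eq:dyadic}
|\EE r_{2^k}-v2^k|\le C2^{k/10},\qquad 2^{-k/2}\sigma_{2^k}\to\sigma.
\end{equation}
By~\eqref{eq:G}, $v\ge\alpha>0$.

Fix $p>2$ and put $b_m=m^{-1/2}\|r_m-\EE r_m\|_p$. Let $m$ and $n$ be powers of two. Rosenthal's inequality and~\eqref{eq:blocks} give
\[
\sqrt{nm}\,b_{nm}\le C_p\big(\sqrt n\,\sigma_m+n^{1/p}\sqrt m\,b_m+n(nm)^{1/10}\big).
\]
Fix $n$ so that $C_pn^{1/p}\le\sqrt n/2$. Then $b_{nm}\le C+b_m/2$, so $b_m$ is bounded along powers of two. With~\eqref{eq:dyadic}, this proves~\eqref{eq:moments} when $t$ is a power of two. For $2^k\le t<2^{k+1}$, Proposition~\ref{p:add} with $s=2^k$ yields
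\[
\|r_t-vt\|_p\le C2^{k/2}+\|r_{t-2^k}-v(t-2^k)\|_p.
\]
Iterating along the binary expansion of $\lfloor t\rfloor$ proves~\eqref{eq:moments} for all $t$.

To control the front between integer times, take a union bound over the events $G(x,k,t^{1/10}/2)$, with integers $|x|\le t^2$ and $0\le k\le t$. It gives
\begin{equation}\label{eq:osc}
\PP\Big[\max_{k\le t}\ \sup_{0\le u\le1}|r_{k+u}-r_k|>t^{1/10}\Big]=O(t^{-\infty}).
\end{equation}
Together with~\eqref{eq:moments} for large $p$, this implies
\begin{equation}\label{eq:sup}
\PP\Big[\sup_{u\le t}|r_u-vu|>t^{2/3}\Big]=O(t^{-\infty}).
\end{equation}
The almost sure convergence follows from the Borel--Cantelli lemma.

The function $v$ is non-decreasing because fronts are monotone in the configuration. The first bound in~\eqref{eq:dyadic} is uniform on compact sets of densities. So, for continuity, it is enough to show that $\rho\mapsto\EE_\rho r_t$ is continuous for fixed $t$. Given $\rho<\rho'$, apply Lemma~\ref{l:add} to ordered configurations with laws $\mu_\rho$ and $\mu_{\rho'}$. The two fronts agree at time $t$ unless the smaller one leaves $[-N,N]$, or a second class particle visits $[-N-1,N+1]$, by that time. This has probability at most $O(N^{-\infty})+C(N,t)(\rho'-\rho)$. Since $\|r_t\|_2$ is bounded locally uniformly in $\rho$, continuity follows. \qed

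\subsection{Positivity of the variance}

We next show that the number $\sigma$ in~\eqref{eq:dyadic} is not zero.

\begin{lemma}\label{l:unbounded}
The sequence $(\sigma_{2^k})_{k\ge0}$ is unbounded.
\end{lemma}

\begin{proof}
Suppose that it is bounded by an integer $\Sigma\ge1$, and let $r'=r^{30\Sigma,0}$. Fix $t=2^k$ and put $J=\ZZ\cap[\EE r_t-10\Sigma,\EE r_t+40\Sigma]$. By Chebyshev's inequality, with probability at least $0.98$ both $r_t$ and $r'_t$ lie in $J$ and $r_t<r'_t$.

Let $q(y)$ be the probability that $S$ makes at least $\max\{1,\dist(y,J)\}$ jumps in one unit of time. Then $q\le1-e^{-\Gamma_+}$ and $\sum_yq(y)\le C$. By Markov's inequality, $\sum_y\eta_t(y)q(y)\le C'$ with probability at least $0.9$. None of these constants depends on $k$.

Assume that both events occur. Construct the process on $[t,t+1]$ by Lemma~\ref{l:add}, with $\xi=0$ and $y_1=r_t$. With probability at least $c$, the particle $Y^1$ makes exactly $r'_t-r_t$ jumps, all of them to the right. Independently, with probability at least $\prod_y(1-q(y))^{\eta_t(y)}\ge c$, every other walk $S^i$ makes fewer than $\max\{1,\dist(y_i,J)\}$ jumps. In that case no other particle jumps from or into $J$, and so $r_{t+1}=r'_{t+1}$.

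Thus the events $\{r_{2^k}<r'_{2^k},\ r_{2^k+1}=r'_{2^k+1}\}$ have probabilities bounded away from zero. But they are disjoint, because two fronts that meet stay together. This is a contradiction.
\end{proof}

By~\eqref{eq:Delta} with $\kappa=1/2$, whenever $\sigma_t\ge1$,
\[
\sigma_{2t}\ge\sqrt2\,\sigma_t\big(1-C\sigma_t^{-1/2}\big).
\]
Lemma~\ref{l:unbounded} provides $k_*$ such that $\sigma_{2^{k_*}}\ge1$ and $C\sigma_{2^{k_*}}^{-1/2}\le1/10$. By induction, $\sigma_{2^{k+1}}\ge\frac65\sigma_{2^k}$ for all $k\ge k_*$. Hence $\prod_{k\ge k_*}(1-C\sigma_{2^k}^{-1/2})>0$, and therefore $\sigma>0$.

\subsection{Proof of Theorem~\ref{t:clt}}

It suffices to treat $u\in[0,1]$. Let $m$ be the power of two in $[T^{3/4},2T^{3/4})$, put $n=\lceil T/m\rceil$, and consider~\eqref{eq:blocks}. By~\eqref{eq:moments} and~\eqref{eq:dyadic},
\[
\frac{n\sigma_m^2}{T}\to\sigma^2,\qquad\frac{n\,\EE[(Z_0-\EE Z_0)^4]}{T^2}\le\frac{Cm}{T}\to0.
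\]
By the invariance principle for triangular arrays, $T^{-1/2}\sum_{j<\lfloor uT/m\rfloor}(Z_j-\EE Z_j)$ converges to $\sigma$ times a Brownian motion. It remains to check that the other terms are $o(\sqrt T)$ in probability, uniformly in $u$.

At multiples of $m$, the error has $L^2$ norm at most
\[
\|r_0\|_2+\sum_{j<n}\|\Delta_j\|_2+n|\EE r_m-vm|\le CT^{1/4+1/10}.
\]
For integers $j<n$ and $i\le m$, Proposition~\ref{p:add} and~\eqref{eq:moments} give $\|r_{jm+i}-r_{jm}-vi\|_{16}\le CT^{3/8}$. There are at most $CT$ such pairs, so the maximum over them has $L^{16}$ norm at most $CT^{7/16}$. Non-integer times are covered by~\eqref{eq:osc}. \qed

\section{Fast fronts}\label{s:fast}

The goal of this section is~\eqref{eq:fast}. We introduce passage times, prove a recursive inequality for their Laplace transforms, and then conclude.

\subsection{Passage times}

For $n>x$, let $T(x,s;n)$ be the first time at which $n$ is reached by an open path that starts in $(-\infty,x]$ at time $s$ \emph{or later}. For $n\le x$, put $T(x,s;n)=s$. Write $T_n=T(0,0;n)$.

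The variable $T(x,s;n)$ is non-increasing in $x$ and has the law of $s+T_{n-x}$. The event $\{T_n\le t\}$ contains $\{r_t\ge n\}$ and is supported in $(-\infty,n]\times[0,t]$. Considering where a path is at time $s$, we also get, for $0\le x<n$,
\begin{equation}\label{eq:split}
T_n\ge T(x,s;n)\qquad\text{on }\{T_{x+1}>s\}.
\end{equation}
The following rough bounds are proved in Appendix~\ref{a:rough}.

\begin{lemma}\label{l:rough}
There exists $\tau\in(0,1]$ such that $\PP[T_n\le\tau]\le Ce^{-n/2}$ for all $n\ge1$. Moreover, for every $w>v$ we have $\PP[T_K\le K/w]=O(K^{-\infty})$.
\end{lemma}

Fix $v<w<w'<v_+$, and choose $\kappa_0>0$ with $e^{-\kappa_0(w'/w-1)}\le1/4$. For a large integer $K$, set
\[
\theta=\kappa_0/K,\qquad\lambda=w'\theta,
\]
and let $s_0$ be the largest multiple of $\tau$ not exceeding $K/w$. For large $K$,
\begin{equation}\label{eq:third}
e^{\theta K-\lambda s_0}\le1/3.
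\end{equation}
Until $K$ is fixed, constants do not depend on it. Define
\[
\Phi(n)=\EE[e^{-\lambda T_n}],\qquad M_n=\sup_{j\le n}e^{\theta j}\Phi(j)\le e^{\theta n}.
\]

\subsection{Estimates on $\Phi$}

We want to show that $M_n$ is bounded. The next lemma limits how much a passage time can be correlated with the particles behind its starting point.

\begin{lemma}\label{l:key}
Let $K$ be large and $x\ge0$. If $H\ge0$ is a function of $(\eta_0(y))_{y\le x}$, then, for all $n$,
\[
\EE\big[He^{-\lambda T(x,0;n)}\big]\le CK^3\|H\|_2\,M_ne^{-\theta(n-x)}.
\]
\end{lemma}

\begin{proof}
By translation invariance and because $M_{n-x}\le M_n$, we may take $x=0$. The case $n\le0$ is trivial, so let $n\ge1$. Use Lemma~\ref{l:add} with the particles in $(-\infty,0]$ as second class particles. Define
\[
\Lambda_k=\max\Big\{0,\ \sup_i\sup_{u\le k}\,(y_i+S^i_u)\Big\}.
\]
Up to time $k$, no second class particle is to the right of $\Lambda_k$. Also, $(H,(\Lambda_k)_k)$ is independent of $\xi$. Denote by $T^\xi$ the passage times of $\xi$. We claim that
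\begin{equation}\label{eq:last}
T_n\ge T^\xi(\Lambda_{k+1}+1,k;n)\qquad\text{for some integer }k\ge0.
\end{equation}

Take a path that realizes $T_n$. Let $k$ be the largest integer such that it visits $(-\infty,\Lambda_{k+1}]$ during $[k,k+1)$. If $n\le\Lambda_{k+1}+1$, the right side of~\eqref{eq:last} equals $k$ and the claim holds. Otherwise, the path leaves this half-line for good at a time in $[k,k+1]$, by stepping to $\Lambda_{k+1}+1$. From then on it is strictly to the right of all second class particles, so it is open for $\xi$. This proves the claim.

Since $\xi\le\eta$,
\[
\EE\big[e^{-\lambda T^\xi(z+1,k;n)}\big]\le e^{-\lambda k}\Phi(n-z-1)\le M_ne^{-\theta n}\,e^{-\lambda k+\theta(z+1)}.
\]
Sum over $k$ and over the value $z$ of $\Lambda_{k+1}$. Independence and the Cauchy--Schwarz inequality give
\[
\EE[He^{-\lambda T_n}]\le\|H\|_2\,M_ne^{-\theta n}\sum_{k,z\ge0}\PP[\Lambda_{k+1}\ge z]^{1/2}\,e^{-\lambda k+\theta(z+1)}.
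\]
By~\eqref{eq:walk} with $b=4\theta$ and a union bound,
\[
\PP[\Lambda_{k+1}\ge z]\le C\theta^{-1}e^{-4\theta z+16\Gamma_+\theta^2(k+1)}.
\]
For large $K$ we have $8\Gamma_+\theta^2\le\lambda/2$. The double sum is then at most $C\theta^{-3/2}\lambda^{-1}\le CK^3$.
\end{proof}

\begin{lemma}\label{l:rec}
If $K$ is large enough, then $e^{\theta n}\Phi(n)\le\frac23M_n$ for all $n>K$.
\end{lemma}

\begin{proof}
On $\{T_K>s_0\}$, we have $T_n\ge T(K,s_0;n)$ by~\eqref{eq:split}. Using~\eqref{eq:third},
\begin{equation}\label{eq:typical}
\EE\big[e^{-\lambda T_n};\,T_K>s_0\big]\le e^{-\lambda s_0}\Phi(n-K)\le\tfrac13M_ne^{-\theta n}.
\end{equation}

Up to a null set, the event $\{T_K\le s_0\}$ is the union of the events
\[
A_{s,x}=\{s-\tau<T_K\le s,\ T_x\le s<T_{x+1}\},\qquad s\in\{\tau,2\tau,\dots,s_0\},\quad x\ge K.
\]
For $x>K$, property~\eqref{eq:split} shows that $A_{s,x}\subset\{T(K,s-\tau;x)\le s\}$. Lemma~\ref{l:rough} therefore gives
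\begin{equation}\label{eq:Asx}
\PP[A_{s,x}]\le\min\big\{O(K^{-\infty}),\,Ce^{-(x-K)/2}\big\}.
\end{equation}

The event $A_{s,x}$ is supported in $(-\infty,x+1]\times[0,s]$. Let $j>2x$. Since $s\le K/w\le j/w$, a walk started at $j$ reaches $x+1$ within time $s$ with probability at most $Ce^{-cj}$, by~\eqref{eq:walk}. Apply~\eqref{eq:influence} backwards from time $s$, removing the particles to the right of $2x$. This produces a function $H\in[0,1]$ of $(\eta_s(y))_{y\le2x}$ such that
\begin{equation}\label{eq:H}
\big|\PP[A_{s,x}\mid\eta_s]-H\big|\le C\sum_{j>2x}e^{-cj}\eta_s(j).
\end{equation}
In particular, $\|H\|_2^2\le\PP[A_{s,x}]+Ce^{-cx}$.

On $A_{s,x}$ we have $T_n\ge T(j,s;n)-s$ for every $j\ge x$. This follows from~\eqref{eq:split} if $n>x$, and is trivial otherwise. By the Markov property at time $s$, we may replace $\one_{A_{s,x}}$ by $\PP[A_{s,x}\mid\eta_s]$ in an expectation of a function of the future. We then use~\eqref{eq:H} and apply Lemma~\ref{l:key} at time $s$: at the point $2x$ for the term $H$, and at the point $j$ for the term $\eta_s(j)$. The result is
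\[
\EE\big[e^{-\lambda T_n};A_{s,x}\big]\le CK^3M_ne^{-\theta n}\Big[e^{2\theta x}\big(\PP[A_{s,x}]+Ce^{-cx}\big)^{1/2}+\sum_{j>2x}e^{-cj+\theta j}\Big].
\]
By~\eqref{eq:Asx}, the bracket is $O(K^{-\infty})$ for $K\le x\le2K$. For $x>2K$ it is at most $Ce^{-cx}$, provided $K$ is large, since then $\theta$ is small. Summing over $x$ and over the at most $CK$ values of $s$,
\[
\EE\big[e^{-\lambda T_n};\,T_K\le s_0\big]\le O(K^{-\infty})\,M_ne^{-\theta n},
\]
uniformly in $n$. Adding~\eqref{eq:typical} completes the proof.
\end{proof}

\subsection{Proof of~\eqref{eq:fast}}

Fix $K$ as in Lemma~\ref{l:rec}. That lemma gives $M_n=M_{n-1}$ for $n>K$, and hence $\Phi(n)\le e^{\kappa_0-\theta n}$ for all $n$. If $r_t\ge v_+t+L$, then $T_n\le(n-L)/v_+$ for $n=r_t$. By Markov's inequality, the probability in~\eqref{eq:fast} is at most
\[
\sum_{n\ge L}e^{\lambda(n-L)/v_+}\Phi(n)\le e^{\kappa_0-\theta L}\sum_{n\ge L}e^{-\theta(1-w'/v_+)(n-L)}\le Ce^{-\theta L}.
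\]

For the lower bound, $r_0=0$ with positive probability. A simple random walk of rate $g(1)$ is at or beyond $(v_++1)L$ at time $L$ with probability at least $e^{-CL}$. Now use~\eqref{eq:srw}. \qed

\section{Slow fronts}\label{s:slow}

It remains to prove~\eqref{eq:slow}. We first define the configurations in which a front may be slow, and then bound the time that the environment spends among them.

\subsection{Bad configurations}

Fix $w\in(0,v)$ and $\epsilon\in(0,1/10)$. By the continuity of $v$, there is $\delta\in(0,\min\{1,\rho/4\})$ with $v(\rho-3\delta)>w$. Let $t$ be large and put $m=t^{1/10}$. Define
\[
\psi(\eta)=\PP^{\eta\one_{[-m^2,m^2]}}[r_m<wm],
\]
with the convention that $r\equiv-\infty$ if no particle is infected. The function $\psi$ is local and non-increasing, and $\PP^\eta[r_m<wm]\le\psi(\eta)$. We also have
\begin{equation}\label{eq:psi}
\EE_{\rho-3\delta}[\psi]=O(t^{-\infty}).
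\end{equation}
Indeed, at density $\rho-3\delta$, the event $\{r_m\ge wm,\ \sup_{u\le m}|r_u|\le m^2/2\}$ has probability $1-O(m^{-\infty})$ by~\eqref{eq:sup}. By~\eqref{eq:influence} and~\eqref{eq:walk}, removing the particles outside $[-m^2,m^2]$ changes this probability by at most $Ce^{-cm}$.

The set of \emph{bad} configurations is
\[
B=\big\{\eta:\psi(\eta(x+\cdot))>\epsilon,\text{ for some }|x|\le t^2\big\}.
\]
The main estimate of this section is the following.

\begin{prop}\label{p:bad}
For all large $t$,
\[
\PP\Big[\int_0^t\one_B(\eta_s)\,ds\ge\epsilon t\Big]\le Ce^{-c\sqrt t}.
\]
\end{prop}

\subsection{Time spent in bad configurations}

For an interval $I$ and a bounded local function $f$, let
\[
\cD_I(f)=\frac14\sum_{x,y\in I,\ |x-y|=1}g(\eta(x))\big(f(\eta^{x,y})-f(\eta)\big)^2.
\]
We write $\mu_\rho[\,\cdot\,]$ for expectation under $\mu_\rho$. Let $\nu_{I,N}$ be the law of $(\eta(x))_{x\in I}$ under $\mu_\rho$, conditioned on $\eta(I)=N$. It does not depend on $\rho$. It increases stochastically with $N$, as one sees by running the coupling of Lemma~\ref{l:add} in $I$ for a long time.

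Dai Pra and Posta~\cite[Theorem 2.1]{dp} proved the following inequality, under conditions on $g$ that are implied by~\eqref{eq:g}. There is a constant $C$, depending only on $g$, such that for all $I$, $N$ and $f$,
\begin{equation}\label{eq:lsi}
\Ent_{\nu_{I,N}}(f^2)\le C|I|^2\,\nu_{I,N}[\cD_I(f)].
\end{equation}
Here $\Ent_\nu(F)=\nu[F\log F]-\nu[F]\log\nu[F]$.

\begin{lemma}\label{l:box}
Let $D$ be a decreasing event that depends only on the sites of $I$. Suppose that $0<\rho'<\rho''$ and $h\ge1$ satisfy
\[
\mu_{\rho'}\big[\eta(I)\le\rho''|I|\big]\ge\tfrac12,\qquad\mu_{\rho'}[D]\le\tfrac12e^{-2h}.
\]
Then the event $A=D\cap\{\eta(I)\ge\rho''|I|\}$ satisfies, for all bounded local $f$,
\[
\mu_\rho[f^2\one_A]\le Ch^{-1}|I|^2\,\mu_\rho[\cD_I(f)]+e^{-h}\mu_\rho[f^2].
\]
\end{lemma}

\begin{proof}
Let $N\ge\rho''|I|$ and $\nu=\nu_{I,N}$. Monotonicity in $N$ gives $\mu_{\rho'}[D]\ge\mu_{\rho'}[\eta(I)\le N]\,\nu[D]$, and so $\nu[D]\le e^{-2h}$. By the entropy inequality,
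\[
h\,\nu[f^2\one_D]\le\Ent_\nu(f^2)+\nu[f^2]\log\nu[e^{h\one_D}]\le\Ent_\nu(f^2)+e^{-h}\nu[f^2].
\]
Apply~\eqref{eq:lsi}, and integrate over $N$ and over the configuration outside $I$.
\end{proof}

We also need the Feynman--Kac bound in the following form, which is justified in Appendix~\ref{a:fk}.

\begin{lemma}\label{l:fk}
Let $V$ be a bounded function of the sites in a finite interval $\Lambda$, and let $b\ge0$. If $\mu_\rho[Vf^2]\le\mu_\rho[\cD_\Lambda(f)]+b\,\mu_\rho[f^2]$ for all bounded local $f$, then
\[
\EE_\rho\Big[\exp\int_0^tV(\eta_s)\,ds\Big]\le e^{bt}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:bad}]
A \emph{$k$-box} is a set of the form $\ZZ\cap[i2^k,(i+1)2^k)$ with $i\in\ZZ$. The \emph{density} of an interval $I$ is $\eta(I)/|I|$. Let $k_0$ and $k_1$ be the smallest integers with $2^{k_0}\ge3m^2$ and $2^{k_1}\ge\sqrt t$. Let $\Lambda$ be the union of the $k_1$-boxes that meet $[-2t^2,2t^2]$. We only consider boxes contained in $\Lambda$.

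For $k_0\le k<k_1$, define
\[
\delta_k=\frac{\delta}{20}\,2^{-(k_1-k)/10},\qquad\rho_{k_1}=\rho-\delta,\qquad\rho_k=\rho_{k+1}-\delta_k.
\]
Then $\rho_{k_0}\ge\rho-2\delta$, and $\delta_k^22^k\ge ct^{1/10}$ for all these $k$. We use three kinds of events.
\begin{enumerate}
\item $B^*$ is the event that some $k_1$-box has density less than $\rho_{k_1}$.
\item For a $(k+1)$-box $I$ with $k_0\le k<k_1$, $A_I$ is the event that $I$ has density at least $\rho_{k+1}$, while one of its halves has density less than $\rho_k$.
\item For a union $J$ of two adjacent $k_0$-boxes, $A'_J$ is the event that $J$ has density at least $\rho-2\delta$, and that $\psi(\eta(x+\cdot))>\epsilon$ for some $x$ with $\ZZ\cap[x-m^2,x+m^2]\subset J$.
\end{enumerate}
If neither $B^*$ nor any $A_I$ occurs, then every $k_0$-box has density at least $\rho-2\delta$. Hence
\begin{equation}\label{eq:cascade}
B\setminus B^*\subset\bigcup_IA_I\cup\bigcup_JA'_J.
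\end{equation}

Let $\mu_\rho[f^2]=1$. For $A_I$, apply Lemma~\ref{l:box} with $\rho'=\rho_k+\delta_k/2$ and $\rho''=\rho_{k+1}$. By~\eqref{eq:conc}, we can take $h=c\,\delta_k^22^k$. This gives
\[
\mu_\rho[f^2\one_{A_I}]\le C2^k\delta_k^{-2}\mu_\rho[\cD_I(f)]+e^{-ct^{1/10}},
\qquad 2^k\delta_k^{-2}\le C\sqrt t\;2^{-4(k_1-k)/5}.
\]
For $A'_J$, apply the lemma with $\rho'=\rho-3\delta$ and $\rho''=\rho-2\delta$. By~\eqref{eq:psi}, Markov's inequality and a union bound over $x$, we can take $h=3\log t$. This gives
\[
\mu_\rho[f^2\one_{A'_J}]\le Ct^{2/5}\mu_\rho[\cD_J(f)]+t^{-3}.
\]
Each edge lies in at most one box of each size, and in at most two intervals $J$. There are at most $Ct^2$ events in~\eqref{eq:cascade}. Summing all these bounds, we get a constant $C_1$ such that
\[
\mu_\rho[f^2\one_{B\setminus B^*}]\le C_1\sqrt t\,\mu_\rho[\cD_\Lambda(f)]+C/t.
\]

Lemma~\ref{l:fk} with $V=\one_{B\setminus B^*}/(C_1\sqrt t)$ now shows that $\EE[\exp\int_0^tV(\eta_s)\,ds]\le C$. So the time spent in $B\setminus B^*$ is at least $\epsilon t/2$ with probability at most $Ce^{-\epsilon\sqrt t/(2C_1)}$. By stationarity and~\eqref{eq:conc}, the time spent in $B^*$ is at least $\epsilon t/2$ with probability at most $2\mu_\rho[B^*]/\epsilon\le Ct^2e^{-c\sqrt t}$.
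\end{proof}

\subsection{Proof of~\eqref{eq:slow}}

We begin with a fixed large time $t$. Let $n=\lfloor t/m\rfloor-1$. Given an offset $u\in[0,m)$, put
\[
s_j=u+jm\quad(0\le j\le n),\qquad X_j=r_{s_{j+1}}-r_{s_j}\quad(0\le j<n).
\]
Call $j$ \emph{unlucky} if $\eta_{s_j}\notin B$, $|r_{s_j}|\le t^2$ and $X_j<wm$. Given the past up to time $s_j$, this has probability at most $\epsilon$, by the definition of $B$. Let $E_u$ be the event that more than $2\epsilon n$ indices are unlucky, or that
\begin{equation}\label{eq:loss}
|r_0|+(r_u-r_0)^-+\sum_{j<n}X_j^-+(r_t-r_{s_n})^->\epsilon t.
\end{equation}

By Azuma's inequality, the first possibility has probability at most $e^{-\epsilon^2n/2}$. Each increment $X$ in~\eqref{eq:loss} is taken over a time at most $2m$. So~\eqref{eq:srw} bounds the conditional expectation of $e^{X^-/\sqrt m}$, given the past, by a constant. Since $|r_0|$ is geometric,~\eqref{eq:loss} has probability at most $C^{n+3}e^{-\epsilon t/\sqrt m}$. Altogether, $\PP[E_u]\le Ce^{-ct^{9/10}}$ for every $u$.

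Consequently, outside an event of probability $Ce^{-c\sqrt t}$, the following three statements hold.
\begin{enumerate}
\item The set of $u$ for which $E_u$ occurs has Lebesgue measure at most $m/3$. This follows from Fubini's theorem and Markov's inequality.
\item The set of $u$ for which more than $3\epsilon t/m$ of the configurations $\eta_{s_j}$ are bad has measure at most $m/3$. This follows from Proposition~\ref{p:bad}.
\item $\sup_{s\le t}|r_s|\le t^2$. This follows from~\eqref{eq:fast} and~\eqref{eq:srw}.
\end{enumerate}
Choose an offset outside the two exceptional sets. At least $n-2\epsilon n-3\epsilon t/m$ of its increments $X_j$ are at least $wm$, and~\eqref{eq:loss} fails. Therefore
\[
r_t\ge w(t-2m-5\epsilon t)-\epsilon t.
\]
As $w<v$ and $\epsilon$ were arbitrary, we have shown that, for every $w<v$,
\begin{equation}\label{eq:fixed}
\PP[r_t\le wt]\le Ce^{-c\sqrt t}\qquad\text{for all }t\ge0.
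\end{equation}

Now fix $w\in(v_-,v)$, and suppose that $r_t\le v_-t-L$ for some $t$. If $t\le L/(2v_-)$, then the front reaches $(-\infty,-L/2]$ by time $L/(2v_-)$. This has probability at most $Ce^{-cL}$, by~\eqref{eq:srw} and the geometric tail of $|r_0|$. Otherwise, $t\in[k,k+1]$ for an integer $k\ge L/(2v_-)-1$. Then either $r_k\le wk$, or the front loses at least $(w-v_-)k-v_-$ during $[k,k+1]$. By~\eqref{eq:fixed} and~\eqref{eq:srw}, this has probability at most $Ce^{-c\sqrt k}$. Summing over $k$ gives the upper bound in~\eqref{eq:slow}.

For the lower bound, let $t=L/v_-$. If no particle visits site $1$ during $[0,t]$, then $r_t\le0=v_-t-L$. Let $q(y)$ be the probability that $y+S$ visits $1$ by time $t$. The sum $\sum_yq(y)$ is the expected size of the range of $S$, so it is at most $C(1+\sqrt t)$. For $q\in[0,1]$,
\[
\mu_\rho\big[(1-q)^{\eta(0)}\big]\ge\max\big\{\mu_\rho[\eta(0)=0],\,1-\rho q\big\}\ge e^{-Cq}.
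\]
By Lemma~\ref{l:add} with $\xi=0$, we conclude that
\[
\PP[r_t\le0]\ge\prod_y\mu_\rho\big[(1-q(y))^{\eta(0)}\big]\ge e^{-C(1+\sqrt t)}.
\]
This proves~\eqref{eq:slow}, and with it Theorem~\ref{t:tails}. \qed

\appendix

\section{Proof of Lemma~\ref{l:rough}}\label{a:rough}

If $T_n\le\tau$, then each of the $n$ edges of $[0,n]$ is crossed by a particle during $[0,\tau]$. Use Lemma~\ref{l:add} with $\xi=0$. Let $N_i$ be the number of jumps of $S^i$ by time $\tau$, and let $d_i=\dist(y_i,[0,n])$. The particle $Y^i$ crosses at most $(N_i-d_i)^+$ of these edges. Since $N_i$ is Poisson with mean $\Gamma_+\tau$, for every $d\ge0$,
\[
\EE\big[e^{(N_i-d)^+}\big]\le1+e^{-d}\,\EE[e^{N_i};N_i\ge1]\le1+C\tau e^{-d}.
\]
Moreover, $\mu_\rho[(1+z)^{\eta(0)}]\le e^{Cz}$ for $z\in[0,1]$. For small $\tau$, Markov's inequality gives
\[
\PP[T_n\le\tau]\le e^{-n}\exp\Big(C\tau\sum_ye^{-\dist(y,[0,n])}\Big)\le e^{-n+C\tau(n+3)}.
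\]
Choosing $\tau$ with $C\tau\le1/2$ proves the first statement.

For the second, let $\ell=\lceil\sqrt K\rceil$. Suppose that an open path starts in $(-\infty,0]$ during $[s-\tau,s)$, where $s\in\tau\NN$, and reaches $K$ by time $K/w$. One possibility is that $T(0,s-\tau;\ell)\le s$, which has probability at most $Ce^{-\ell/2}$. Otherwise, the path stays to the left of $\ell$ up to time $s$. Then~\eqref{eq:nocross} shows that $r^{\ell,s}$ reaches $K$ within time $K/w$. Since $w>v$, this has probability $O(K^{-\infty})$ by~\eqref{eq:sup}. A union bound over the at most $CK$ values of $s$ finishes the proof. \qed

\section{Proof of Lemma~\ref{l:fk}}\label{a:fk}

Consider first the process on a discrete torus that contains $\Lambda$, started from the product measure of density $\rho$. Given the total number of particles, it is a finite reversible Markov chain. Its Dirichlet form is at least the expectation of $\cD_\Lambda$. Applying the hypothesis to functions supported on this finite state space, we see that the largest eigenvalue of $\mathcal L+V$ is at most $b$. The Feynman--Kac formula~\cite[Appendix 1, Section 7]{kl} then gives the claimed bound, and we average over the number of particles.

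Now let the size of the torus go to infinity. Compare both the process on the torus and the process on $\ZZ$ with the one made of the particles that start in $[-n,n]$, using Lemma~\ref{l:add}. For large $n$, with high probability, no other particle visits $\Lambda$ by time $t$. For fixed $n$ and a large torus, with high probability, no particle from $[-n,n]$ travels a quarter of the way around the torus by time $t$. Hence the law of the trajectory in $\Lambda\times[0,t]$ converges in total variation. Since $V$ is bounded, the inequality passes to the limit. \qed

\end{document}
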